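\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\newcommand{\B}[1]{{\mathbf #1}}
\newcommand{\F}[1]{{\mathfrak #1}}
\newcommand\OP{\operatorname}
\newcommand\Homeo{\OP{Homeo}}
\newcommand\id{\OP{id}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\title{On distorted homeomorphisms of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed orientable surface of positive genus. We prove that an
element of $\Homeo_0(S)$ is distorted if and only if it is non-spreading, and
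that this happens exactly when its conjugates approximate a translation of the
torus or, in higher genus, the identity. This confirms two conjectures of
Militon.

On the torus it follows that the criterion of Gal and K\k edra, which deduces
undistortion from Nielsen nonequivalent invariant measures, is necessary as
well as sufficient. We also show that this criterion fails in the group of all
homeomorphisms of the torus.
\end{abstract}

\maketitle

\section{Introduction and the statement of the results}

Let $X$ be a compact path-connected space with a universal cover, and let
$\Homeo(X,\F a)$ be the stabiliser of a class $\F a=[\alpha]\in H^1(X;\B R)$.
For $g$ in this group, $g^*\alpha-\alpha$ has a primitive $\F K_\alpha(g)$,
which is continuous for a suitable $\alpha$. Two $g$-invariant probability
measures are {\bf $\F a$-Nielsen equivalent} if $\F K_\alpha(g)$ has the same
integral against both. Gal and K\k edra \cite[Theorem 1.1]{GK} proved that an
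element with two nonequivalent invariant measures is undistorted in
$\Homeo(X,\F a)$. For closed orientable surfaces and the identity component
$\Homeo_0$, we replace this sufficient condition by a characterisation. The
definition of distortion is recalled in Section~\ref{SS:distortion}.

Let $S$ be a closed connected orientable surface of positive genus, with
universal cover $P$ and deck group $\Gamma$. Equip $P$ with a lifted length
metric $d$ and fix a compact fundamental domain $D$. Every $g\in\Homeo_0(S)$
has a lift $\tilde g$ commuting with $\Gamma$. Following Militon \cite{M2}, we
call $g$ {\bf non-spreading} if $\OP{diam}\tilde g^n(D)=o(n)$.

Our main result is proven in Section~\ref{SS:main}.

\begin{theorem}\label{T:main}
The following conditions on $g\in\Homeo_0(S)$ are equivalent.
\begin{enumerate}
\item The element $g$ is distorted in $\Homeo_0(S)$.
\item The homeomorphism $g$ is non-spreading.
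\item The $C^0$-closure of the conjugacy class of $g$ in $\Homeo_0(S)$
contains a translation if $S$ is the torus, and the identity otherwise.
\end{enumerate}
If $S$ is the torus then they are also equivalent to the next one.
\begin{enumerate}
\item[(4)] For every $\F a\in H^1(S;\B R)$, all $g$-invariant probability
measures are $\F a$-Nielsen equivalent.
\end{enumerate}
\end{theorem}

The new implications are $(2)\Rightarrow(3)$ and its consequence
$(2)\Rightarrow(1)$. Both were conjectured by Militon
\cite[Sections 1 and 2]{M2}. The sphere was treated by Calegari and Freedman
\cite{CF} and surfaces with boundary by Militon \cite{M2}, so the distorted
elements of $\Homeo_0$ are now known for every compact orientable surface.

\begin{example}
In higher genus, condition (4) does not imply distortion. Take an annulus
around an essential separating curve. Let $g$ be supported in it and rotate its
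circles by varying angles. Every class is represented by a closed form
vanishing on the annulus, so (4) holds. However, $g$ is spreading, and hence
undistorted in $\Homeo_0(S)$.
\hfill$\diamondsuit$
\end{example}

We deduce $(2)\Rightarrow(3)$ from two statements that also apply to spreading
homeomorphisms. For the torus $\B T^2=\B R^2/\B Z^2$, the {\bf rotation set}
$\rho(\tilde g)$ is the compact convex set of the vectors
$\int(\tilde g-\id)\,d\mu$, where $\mu$ runs over the invariant probability
measures. The next theorem is proven in Section~\ref{SS:torus}.

\begin{theorem}\label{T:torus}
Let $g\in\Homeo_0(\B T^2)$ and let $\Delta\subset\B R^2$ be an open triangle
containing $\rho(\tilde g)$. There is $h\in\Homeo_0(\B T^2)$ such that
$$
\tilde h\tilde g\tilde h^{-1}(z)-z\in\Delta\qquad\text{for all }z\in\B R^2.
$$
\end{theorem}

The hypothesis is also necessary, because the rotation set is invariant under
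such conjugations. In higher genus the lift $\tilde g$ is unique, and we put
$\|g\|:=\sup_z d(z,\tilde gz)$. The following is proven in
Section~\ref{SS:hyperbolic}.

\begin{theorem}\label{T:hyperbolic}
Suppose that $S$ has genus at least two. For every $\varepsilon>0$ there is
$\kappa>0$ with the following property. If $g\in\Homeo_0(S)$ satisfies
$\|g^n\|<\kappa n$ for some $n\geq1$, then $\|hgh^{-1}\|<\varepsilon$ for some
$h\in\Homeo_0(S)$.
\end{theorem}

Theorem~\ref{T:torus} also shows that the group $\Homeo(X,\F a)$ in the theorem
of Gal and K\k edra cannot be enlarged to $\Homeo(X)$. The proof and an example
are in Section~\ref{S:further}.

\begin{corollary}\label{C:full}
Suppose that the rotation set of $g\in\Homeo_0(\B T^2)$ is a nondegenerate
segment of irrational slope. Then $g$ is undistorted in $\Homeo(\B T^2,\F a)$
for every nonzero integral class $\F a$, but it is distorted in
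$\Homeo(\B T^2)$.
\end{corollary}

\subsection{Distortion in groups}\label{SS:distortion}
An element $g$ of a group $G$ is {\bf distorted} if it lies in a finitely
generated subgroup whose word norm satisfies $\tau(g):=\lim|g^n|/n=0$.
Otherwise it is {\bf undistorted}.

To construct such subgroups we use two known facts. The first is the
fragmentation lemma of Edwards and Kirby \cite{EK}, in the form stated in
\cite[Lemma 9]{MR}. The second is due to Militon \cite[Lemma 4.5]{M1}, who
builds on \cite{Av,CF}; see also \cite[Section 3]{M2}.
\begin{itemize}
\item[(F)] Given an open cover $B_1,\dots,B_m$ of $S$, every homeomorphism
sufficiently close to the identity is a product $\beta_m\cdots\beta_1$ with
$\beta_k$ supported in $B_k$.
\item[(A)] Any sequence $(f_n)$ of homeomorphisms supported in a fixed closed
disc of $S$ lies in a finitely generated subgroup of $\Homeo_0(S)$ in which
$|f_n|\leq14\log n+14$.
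\end{itemize}

\subsection*{Historical remarks}
Militon \cite{M1} proved $(1)\Rightarrow(2)$. He obtained the converse under
the stronger assumption that $\liminf d_n\log d_n/n=0$, where
$d_n=\OP{diam}\tilde g^n(D)$. In \cite{M2} he proved $(3)\Rightarrow(1)$ and
the analogue of Theorem~\ref{T:main} for surfaces with boundary. This extended
a result on the annulus by B\'eguin, Crovisier, Le Roux and Patou \cite{BCLP}.
On the torus, Kwapisz \cite{Kw} obtained (3) for $C^1$ diffeomorphisms whose
rotation set is a single vector $(a,b)$ with $1,a,b$ rationally independent.
The implication $(2)\Rightarrow(3)$ for closed surfaces is recorded as open in
the problem list \cite{NY}.

The idea of simplifying the intersections of three cross-sections of the
suspension goes back to Kwapisz. We carry it out for arbitrary homeomorphisms
and arbitrary triangles. Producing parallel curves from the iterates of a
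single curve is in the spirit of \cite{BCLP,M2}. On a closed surface two
families of curves have to be controlled at once, which is the purpose of
Sections~\ref{SS:ladders}--\ref{SS:hyperbolic}.

\section{Proofs of main results}

\subsection{From conjugates to distortion}
The following is a variant of Militon's implication $(3)\Rightarrow(1)$. Let
$\mathcal R$ be the group of translations if $S$ is the torus, and the trivial
group otherwise.

\begin{lemma}\label{L:distortion}
Let $G\subset\Homeo(S)$ be generated by $\Homeo_0(S)$ and finitely many further
elements. If the closure of the $G$-conjugacy class of $g\in\Homeo_0(S)$ meets
$\mathcal R$, then $g$ is distorted in $G$.
\end{lemma}

\begin{proof}
Cover $S$ by the interiors of finitely many closed discs. By (F), every element
of $\Homeo_0(S)$ is a product of homeomorphisms supported in these discs. The
number of factors can be bounded on a neighbourhood $V$ of the compact group
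$\mathcal R$. For each $k$ choose $h_k\in G$ with $s_k:=h_kg^kh_k^{-1}\in V$.

Applying (A) to the factors of the $s_k$, we get a finite set for which
$|s_k|=O(\log k)$. Each $h_k$ is an element of $\Homeo_0(S)$ times a word in
the additional generators. So, by (A) again, we can enlarge the finite set to
generate $g$ and all the $h_k$. Since $g^{km}=h_k^{-1}s_k^mh_k$ for every $m$,
we obtain $\tau(g)\leq|s_k|/k$, and this tends to zero.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}\label{SS:main}
We assume Theorems \ref{T:torus} and \ref{T:hyperbolic}. The implication
$(3)\Rightarrow(1)$ is Lemma~\ref{L:distortion}. The implication
$(1)\Rightarrow(2)$ holds because each letter of a word moves the points of $P$
by a bounded amount.

Let $S$ be the torus. Taking for $\alpha$ a constant form, we have
$\F K_\alpha(g)=\alpha(\tilde g-\id)$ up to a constant. Thus (4) says that
$\rho(\tilde g)$ is a point. This is equivalent to (2), since
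$\frac1n\tilde g^n(D)$ converges to $\rho(\tilde g)$ \cite{MZ}.
Theorem~\ref{T:torus}, applied to small triangles, then gives (3).

In higher genus, assume (2), use a hyperbolic metric, and put
$z_n=\tilde g^nz_0$. For each $\gamma\in\Gamma$, the points $z_0$ and
$\gamma z_0$ are joined by a finite chain of translates of $D$. Hence
$d(z_n,\gamma z_n)=o(n)$. If the axes of $\gamma_1$ and $\gamma_2$ have no
common endpoint, then $\max_id(z,\gamma_iz)\geq d(z,z_0)-\OP{const}$ for all
$z$. Therefore $d(z_n,z_0)=o(n)$, so $\|g^n\|=o(n)$, and
Theorem~\ref{T:hyperbolic} gives (3).
\qed

\subsection{Arrangements in the mapping torus}
Let $g$ and $\Delta$ be as in Theorem~\ref{T:torus}. Choose a closed triangle
$\Delta'\subset\Delta$ with rational vertices and with $\rho(\tilde g)$ in its
interior. Write
$$
\Delta'=\{v\in\B R^2\mid L_i(v,1)\geq0\text{ for }i=1,2,3\},
$$
where the $L_i(v,t)$ are independent integral linear forms on $\B R^3$,
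normalised so that $L_1+L_2+L_3=ct$ with $c>0$. Put $L=(L_1,L_2,L_3)$. Fix an
integer $N\geq5$ so large that $v\in\Delta$ whenever $L_i(v,1)\geq-2/N$ for all
$i$.

For large $n$, the map $u=\frac1n\sum_{j=0}^{n-1}\tilde g^j$ satisfies
$$
u\circ\tilde g-u=(\tilde g^n-\id)/n\in\OP{int}\Delta'.
$$
After a small perturbation, $u$ is smooth. It still commutes with $\B Z^2$, and
$u\circ\tilde g-u$ still takes values in $\OP{int}\Delta'$.

Since $g$ is only continuous, we work in the mapping torus of a nearby
diffeomorphism and keep track of where the two maps differ. Choose three sets
$B_1,B_2,B_3\subset\B T^2$ whose interiors cover the torus, each a finite
disjoint union of small closed discs. By (F), a diffeomorphism $f$ close enough
to $g$ satisfies $g=f\beta_3\beta_2\beta_1$ with $\beta_k$ supported in $B_k$.
Let $\tilde f$ be the lift close to $\tilde g$. The group $\B Z^3$ acts freely
and cocompactly on $Z=\B R^2\times\B R$ by
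$$
(m,k)\cdot(z,t)=(\tilde f^{-k}z+m,\,t+k).
$$
An {\bf obstacle} is a $\B Z^3$-translate of a set $B\times\{k/4\}$, where $B$
is a lift of one of the discs of $B_k$.

An {\bf arrangement} is a collection of smooth functions
$\tau_{i,p}\colon\B R^2\to\B R$, for $i=1,2,3$ and $p\in\B Z$, strictly
increasing in $p$. We require that their graphs $\Sigma_{i,p}$, called
{\bf sheets}, are in general position, miss the obstacles, and satisfy
$$
\gamma\Sigma_{i,p}=\Sigma_{i,p+NL_i(\gamma)}\qquad(\gamma\in\B Z^3).
$$

\begin{lemma}
If the discs are small enough and $f$ is close enough to $g$, then an
arrangement exists.
\end{lemma}

\begin{proof}
Let $\omega$ be the convolution of $\max(0,1-|t|)$ with a mollifier, and put
$$
U(z,t)=\sum_{k\in\B Z}\omega(t-k)\,u(\tilde f^kz).
$$
Then $U((m,k)\cdot w)=U(w)+m$. The derivative $\partial_tU$ is a convex
combination of values of $u\circ\tilde f-u$. It therefore lies in a compact
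subset of $\OP{int}\Delta'$ that is independent of $f$ near $g$.

The oscillation of $U$ on each obstacle is as small as we please. For
$0\leq t\leq1$, add to $U$ three terms $\omega_k(t)\zeta_k(z)$, and extend
equivariantly. Here $\omega_k$ is a fixed bump function concentrated near
$k/4$, and $\zeta_k$ is smooth, periodic and uniformly small. In this way we
make $U$ constant on each obstacle while keeping
$\partial_tU\in\OP{int}\Delta'$.

The functions $t_i=NL_i(U,t)$ have $\partial_tt_i$ bounded below by a positive
constant, and $t_i\circ\gamma=t_i+NL_i(\gamma)$. By Sard's theorem, the level
sets $\{t_i=p+\theta_i\}$ form an arrangement for generic
$(\theta_1,\theta_2,\theta_3)$.
\end{proof}

In any arrangement, a sheet $\Sigma_{i,p}$ is a plane on which the subgroup
$\ker L_i\cong\B Z^2$ acts freely and properly, hence cocompactly. So the three
families descend to closed surfaces in $Z/\B Z^3$, and $t_i-p$ is uniformly
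bounded on $\Sigma_{i,p}$. Choose an arrangement with the least number of
triple points in $Z/\B Z^3$ and, subject to this, with the least number of
double curves.

\begin{lemma}\label{L:minimal}
In this arrangement, two sheets from different families meet in exactly one
line. Three sheets from different families meet in exactly one point.
\end{lemma}

\begin{proof}
Both surgeries below keep the sheets arbitrarily close to the union of the old
ones, so the obstacles remain avoided.

\emph{Two sheets.} Let $\Lambda=\ker L_1\cap\ker L_2\cong\B Z$. The function
$t_2$ tends to $+\infty$ and $-\infty$ at the two ends of the annulus
$\Sigma_{1,p}/\Lambda$. Hence $\Sigma_{2,q}/\Lambda$ meets this annulus in
finitely many circles, whose union separates the ends. We must show that there
is only one circle.

If there are several, some complementary region in the annulus is relatively
compact. After possibly interchanging the two families, we obtain a relatively
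compact component $R$ of the part of $Z/\Lambda$ lying above a sheet of the
first family and below a sheet of the second. Another sheet of these two
families that meets $\overline R$ cuts off a smaller component of the same
kind. So we may assume that no such sheet exists. Near each of its boundary
points, $R$ lies above the first family and below the second. It follows that
the translates of $\overline R$ under $\B Z^3/\Lambda$ are pairwise disjoint.

Exchange the top and the bottom of $R$ and of all its translates, and round the
corners so as to separate the two sheets. The new sheets are again graphs. The
double curves along which the top and the bottom met disappear, and no triple
point is created. If the third family met these curves, the number of triple
points drops. Otherwise the number of double curves drops. Both cases
contradict minimality.

\emph{Three sheets.} Fix one sheet from each family and write
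$\tau_1,\tau_2,\tau_3$ for the corresponding functions. We claim that
$\{\tau_1<\min(\tau_2,\tau_3)\}$ has no bounded component.

Otherwise the part of $Z$ above the first sheet and below the other two has a
bounded component $R$. As before, after changing the three sheets, we may
assume that no other sheet meets $\overline R$. The translates of $\overline R$
are then pairwise disjoint. Let $\Omega\subset\B R^2$ be the projection of $R$.
Its frontier lies in the two lines $\{\tau_1=\tau_2\}$ and $\{\tau_1=\tau_3\}$.
Being compact, this frontier contains the projection of a triple point.

On a small neighbourhood of $\overline\Omega$ we have
$\tau_1>\min(\tau_2,\tau_3)$ outside $\overline\Omega$. Increase $\tau_1$
inside this neighbourhood so that it slightly exceeds $\min(\tau_2,\tau_3)$ on
$\overline\Omega$. Do this equivariantly and in general position. The inequality
$\tau_1>\min(\tau_2,\tau_3)$ now holds on the whole neighbourhood. Thus a
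triple point has been removed and none has been created, which proves the claim.
The same holds with the indices permuted.

Consider the set where $\min(\tau_1,\tau_2,\tau_3)$ is attained at least twice.
It is a trivalent graph whose vertices correspond to the triple points of our
three sheets. Along the double line of the first two sheets, $t_3$ tends to
$+\infty$ at one end and to $-\infty$ at the other, and similarly for the other
two lines. So the graph has finitely many vertices, and each line contributes
exactly one end to it. By the claim, the graph has no cycle. A trivalent forest
with three ends has exactly one vertex.
\end{proof}

\subsection{Proof of Theorem \ref{T:torus}}\label{SS:torus}
By Lemma~\ref{L:minimal}, every sheet is cut by the other two families into a
standard grid of quadrilaterals. Proceeding cell by cell, we construct a
homeomorphism $\xi$ from the union of the sheets onto the union of the planes
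$\{\xi_i=p\}$ in $\B R^3$ such that $\xi\circ\gamma=\xi+NL(\gamma)$. A point
lies below, on or above $\Sigma_{i,p}$ according as its coordinate $\xi_i$ is
less than, equal to or greater than $p$.

Thicken the obstacles to thin boxes that miss the sheets. Inside these boxes,
modify the vertical flow by inserting isotopies from the identity to the
$\beta_k$. We get a $\B Z^3$-invariant topological flow along which $t$ grows
at unit speed. It carries $(z,0)$ to $(0,1)\cdot(\tilde gz,0)$ in time one.
Since it is vertical near the sheets, it crosses them only upwards.

Consider the stepped surface
$$
\Pi=\Big\{\xi\in\B R^3\ \Big|\ \sum(\lceil\xi_i\rceil-1)<0\leq
\sum\lfloor\xi_i\rfloor\Big\}.
$$
It is a closed subset of the union of the planes above, it is invariant under
$NL(\B Z^2\times\{0\})$, and $0\leq\sum\xi_i\leq2$ on it. Along an orbit, let
$a_i$ be the index of the highest sheet of the $i$-th family that has been
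reached. Then $a_1+a_2+a_3$ is nondecreasing and equals $Nct+O(1)$. The orbit
meets $\xi^{-1}(\Pi)$ exactly at the moment when this sum becomes nonnegative.
Similarly, each line parallel to $(1,1,1)$ meets $\Pi$ exactly once.

Let $F(z)\in\Pi$ be the value of $\xi$ at the point where the orbit of $(z,0)$
meets $\xi^{-1}(\Pi)$. The map $F$ is an equivariant bijection with a
continuous inverse. It is therefore a homeomorphism, by compactness of the
quotients. Let $\OP{pr}\colon\B R^3\to\B R^2$ be the linear map that kills
$(1,1,1)$ and sends $NL(v,0)$ to $v$. Then $\tilde h:=\OP{pr}\circ F$ is a
homeomorphism commuting with $\B Z^2$, so it lifts some $h\in\Homeo_0(\B T^2)$.

The orbit of $(z,0)$ contains the points with coordinates $F(z)$ and
$F(\tilde gz)+NL(0,1)$. The coordinate sum of the second exceeds that of the
first by at least $Nc-2\geq3$, so the second point comes later. As sheets are
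crossed only upwards,
$$
F_i(\tilde gz)-F_i(z)+NL_i(0,1)>-1\qquad(i=1,2,3).
$$
Put $v=\tilde h\tilde gz-\tilde hz$. The vector $F(\tilde gz)-F(z)$ has
coordinate sum in $[-2,2]$, so it differs from $NL(v,0)$ by at most $2/3$ in
each coordinate. Hence $L_i(v,1)\geq-2/N$ for all $i$, and $v\in\Delta$.
\qed

\subsection{Walls and ladders}\label{SS:ladders}
From now on $S$ has genus $\mathsf g\geq2$, and we denote $\tilde g$ simply by
$g$. Realise $S$ as a double cover of the torus
$\B R^2/((2\mathsf g-2)\B Z\times\B Z)$ branched at all the integer points.
Then $S$ is tiled by unit squares, the angle at every vertex is $4\pi$, and the
directions ``up'' and ``right'' are well defined. The cover $P$ is a CAT(0)
square complex. It suffices to prove Theorem~\ref{T:hyperbolic} for this
metric.

A {\bf wall} is a horizontal or vertical line of $P$ through the centres of
squares. A wall $\lambda$ has a cyclic stabiliser $\Gamma_\lambda$. It is the
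middle line of an open flat strip $A_\lambda$ of width one, which is foliated
by parallel lines called {\bf leaves}. The strips of two distinct walls meet
only if the walls cross. The positive side of a wall is its upper or right
side. By the Gauss--Bonnet formula, four walls cannot bound a quadrilateral.
In other words,
\begin{equation}\label{Eq:pin}
\text{at most one wall crosses two given distinct horizontal walls.}
\end{equation}

Let $T_1$ and $T_2$ be the trees dual to the horizontal and the vertical walls,
with edges of length one. Let $p_i\colon P\to T_i$ be the projections, so that
$p_1$ collapses horizontal leaves and $p_2$ collapses vertical ones. A wall of
one direction projects isometrically onto a line of the other tree, called its
{\bf axis}. Put
$$
d_i(z,z')=d_{T_i}(p_iz,p_iz'),\qquad\|g\|_i=\sup_zd_i(z,gz).
$$
We have $\|g\|\leq\|g\|_1+\|g\|_2$ and
$\|hgh^{-1}\|_i\leq\|g\|_i+2\|h\|_i$.

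Let $c_i^K$ be the family of the leaves of direction $i$ at distances
$(k-\frac12)/K$, $1\leq k\leq K$, from a side of their strip. Thus $c_i^1$
consists of the walls. A {\bf system of type} $c_i^K$ is a $\Gamma$-invariant
family of disjoint polygonal lines whose image in $S$ is a multicurve isotopic
to that of $c_i^K$. It suffices that the components are homotopic \cite{Ep}.
We always take systems in general position. The next lemma is proven in the
appendix.

\begin{lemma}\label{L:bigons}
Let $\{i,j\}=\{1,2\}$ and let $\B e$ be a system of type $c_i^K$. Suppose that
every arc of $\B e$ with both endpoints on the same leaf $\delta\in c_j^N$
stays within $d_j$-distance $\sigma$ of $\delta$. Then there is
$h\in\Homeo_0(S)$ with $h(\B e)=c_i^K$ and $\|h\|_j\leq\sigma+2/N$.
\end{lemma}

Most of our systems will come from the following structure. A {\bf ladder} of
length $K\geq2$ for $g$ assigns to each wall $\lambda$ of direction $i$,
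$\Gamma$-equivariantly, open sets $U_1,\dots,U_K\subset P$ with these
properties.
\begin{enumerate}
\item[(a)] In the annulus $P/\Gamma_\lambda$, each $U_k$ has compact frontier,
contains a neighbourhood of the positive end and misses one of the negative
end.
\item[(b)] The sets $\overline{U_k}$ and $g^{\pm1}\overline{U_k}$ are contained
in $U_{k+1}$.
\item[(c)] The frontiers of sets assigned to distinct walls are disjoint.
\end{enumerate}
A {\bf slab} for $\lambda$ is the region between two leaves crossing $\lambda$.
It has a positive and a negative end. We call it {\bf $r$-passable} if its
interior contains the $r$-neighbourhood of a leaf crossing $\lambda$ with the
following property. For every $k$, each point of $U_k$ in this neighbourhood is
joined to the positive end by a ray lying in $U_k$ and in the interior of the
slab.

\begin{lemma}\label{L:ladder}
Given a ladder and $r>0$, there is a system $\B e$ of type $c_i^K$ whose lines
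$e_1,\dots,e_K$ parallel to $\lambda$ lie within distance $r$ of the frontiers
of $U_1,\dots,U_K$, and such that:
\begin{enumerate}
\item if $h\in\Homeo_0(S)$ maps $\B e$ to $c_i^K$, then
$\|hgh^{-1}\|_i\leq3/K$;
\item no $e_k$ crosses an $r$-passable slab for $\lambda$ in both directions.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the annulus and lift the result. Let $E_k$ be a regular
neighbourhood of the union of those triangles of a very fine triangulation that
meet $\overline{U_k}$. Every point of $E_k$ is joined to $U_k$ by a very short
path in $E_k$. By (a) and (b), we can arrange that $E_k$ and $g^{\pm1}E_k$ lie
in $U_{k+1}$. Let $e_k$ be the essential boundary circle of $E_k$ nearest to
the negative end. By (c), the resulting lines are pairwise disjoint, so they
form a system of type $c_i^K$.

The essential circles $e_k$ and $g^{\pm1}e_k$ lie in the interior of $E_{k+1}$,
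and hence on the positive side of $e_{k+1}$. Consequently, at most one line of
a given wall separates a point $z$ from $gz$. If lines of three walls did so,
then all $K$ lines of the middle wall would. So at most two lines of $\B e$
separate $z$ from $gz$, which gives (1).

Suppose that $e_k$ crosses a passable slab in both directions. Along one of the
two crossing arcs, $E_k$ lies locally on the side of the negative end. Start
where this arc meets the distinguished leaf, follow a short path in $E_k$ to
$U_k$, and continue along a ray to the positive end. This path stays in the
slab and can be pushed into the interior of $E_k$. It then passes from the
negative side of the arc to the positive end without meeting the arc, which is
impossible.
\end{proof}

We shall also use the barycentre of $n$ points in a complete CAT(0) space
\cite[Section 6]{St}. It is symmetric, commutes with isometries, and lies in
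the closed convex hull of the points. Moving one point by a distance $s$ moves
the barycentre by at most $s/n$.

\subsection{Two preliminary conjugations}
The first conjugation relies on \eqref{Eq:pin}, which has no analogue on the
torus.

\begin{proposition}\label{P:free}
Suppose that $\|g^n\|<n/(4J)$ for some positive integers $n$ and $J$. After a
conjugation in $\Homeo_0(S)$, the following holds for $|j|\leq J$. We have
$\|g^j\|_2\leq12$, and $g^j\lambda\cap\mu=\emptyset$ for any two distinct
horizontal walls $\lambda$ and $\mu$.
\end{proposition}

\begin{proof}
Let $u(z)\in P$ be the barycentre of $z,gz,\dots,g^{n-1}z$. The map $u$ is
continuous and equivariant, and $d(u(gz),u(z))<1/(4J)$. The signed distance
from $u(z)$ to a wall $\lambda$ is a proper function on $P/\Gamma_\lambda$,
with opposite signs at the two ends. So there is an essential polygonal circle
on which its absolute value is less than $1/4$. Choose these circles
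equivariantly, and denote their lifts by $\lambda^*$. For $|j|\leq J$ we have
$u(g^j\lambda^*)\subset A_\lambda$. Therefore
\begin{equation}\label{Eq:zones}
g^j\lambda^*\cap\mu^*\neq\emptyset\ \Longrightarrow\
\lambda=\mu\text{ or }\lambda\text{ crosses }\mu.
\end{equation}
In particular, we have systems of types $c_1^1$ and $c_2^1$. After a piecewise
linear conjugation, we may assume that $\delta^*=\delta$ for every vertical
wall $\delta$. By \eqref{Eq:zones}, at most one vertical wall separates $z$
from $g^jz$, so $\|g^j\|_2\leq2$.

\emph{Pushing the horizontal lines.} Fix a horizontal wall $\lambda$. Let
$\delta_m$, $m\in\B Z$, be the walls crossing it, from left to right. They are
the only vertical walls that meet $\lambda^*$. Let $Y$ be the complementary
region of the horizontal system lying just above $\lambda^*$. Each point of
$\lambda^*\cap\delta_m$ is an endpoint of an arc of $\delta_m$ crossing $Y$,
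which we label by $m$. Such an arc is {\bf returning} if it ends on
$\lambda^*$, in which case it cuts off a half-disc from $Y$. Otherwise it is a
{\bf through} arc.

By \eqref{Eq:zones}, a through arc with label $m$ ends on $\mu_m^*$, where
$\mu_m$ is the next wall crossed by $\delta_m$ above $\lambda$. Every label
occurs on some through arc. By \eqref{Eq:pin}, the walls $\mu_m$ are distinct,
and they occur in the order of their indices around $Y$. Since the arcs are
disjoint, the labels of the through arcs are nondecreasing along $\lambda^*$.

Call a half-disc {\bf deep} if it lies in a half-disc with a different label.
Let $W_\lambda$ be the union of $\lambda^*$ and all its deep half-discs. Push
$\lambda^*$ equivariantly across these half-discs, to obtain a line
$\lambda^+$ very close to $W_\lambda$.

A returning arc whose half-disc is not deep has the same label as the outermost
returning arc enclosing it. That outermost arc can be joined to the nearest
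through arc on its left without crossing a vertical wall, so their labels
differ by at most one. Thus the labels met along $\lambda^+$ differ by at most
one from a nondecreasing sequence. An arc of $\lambda^+$ with both ends on
$\delta_m$ therefore meets only labels within $2$ of $m$. It stays within
$d_2$-distance $3$ of $\delta_m$.

\emph{The iterates remain disjoint.} We claim that
$g^jW_\lambda\cap W_\mu=\emptyset$ for distinct horizontal walls and
$|j|\leq J$. Let $Q\subset Q'$ be half-discs at $\lambda^*$, cut off by arcs
$\beta\subset\delta$ and $\beta'\subset\delta'$, where $\delta\neq\delta'$. By
\eqref{Eq:pin}, the wall $\mu$ does not cross both $\delta$ and $\delta'$. By
\eqref{Eq:zones}, the line $\mu^*$ then misses the boundary of $g^jQ$ or that
of $g^jQ'$. Being unbounded, it misses $g^jQ$. Hence $\mu^*$ misses
$g^jW_\lambda$. Symmetrically, $g^j\lambda^*$ misses $W_\mu$.

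Suppose now that $g^jQ$ meets a deep half-disc at $\mu^*$, cut off by an arc
$\beta_1$. By what we have just shown, neither disc contains the other, and
$g^j\beta$ must meet $\beta_1$. By \eqref{Eq:zones}, $\beta_1\subset\delta$. So
$\mu$ crosses $\delta$, and hence does not cross $\delta'$. The unbounded
connected set $\mu^*\cup\beta_1$ then meets $g^jQ'$ but not its boundary. This
contradiction proves the claim.

Taking $\lambda^+$ close enough to $W_\lambda$, we get
$g^j\lambda^+\cap\mu^+=\emptyset$. Lemma~\ref{L:bigons} with $K=N=1$ and
$\sigma=3$ gives $h$ with $h(\lambda^+)=\lambda$ for all $\lambda$ and
$\|h\|_2\leq5$. The conjugate $hgh^{-1}$ has the required properties.
\end{proof}

The second conjugation makes $g$ small in one direction while keeping many of
its iterates bounded in the other. The bound must not depend on $J$.

\begin{proposition}\label{P:fine}
Suppose that $J\geq2$ and $\|g^n\|<n/(8J)$ for some $n$. After a conjugation in
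$\Homeo_0(S)$, we have $\|g\|_1\leq3/J$ and $\|g^j\|_2\leq C:=216$ for
$|j|\leq J$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{P:free} with $2J$ in place of $J$. For a horizontal wall
$\lambda$, let $H_k$ be the open half-plane above the leaf at distance $k\eta$
below $\lambda$. Put
$$
U_k=\bigcup_{|j|\leq k}g^jH_k\qquad(1\leq k\leq J).
$$
For small $\eta>0$ this is a ladder, because $g^j\lambda\cap\mu=\emptyset$ for
$|j|\leq2J$. Let $\B e$ be given by Lemma~\ref{L:ladder} with $r=1$. The
projections to $T_2$ of the lines $e_k$ stay within $13$ of the axis of
$\lambda$.

Every slab of width $60$ is $1$-passable. Indeed, take a leaf $\delta$ crossing
$\lambda$ near the middle of the slab. Let $z=g^jz'$ be within distance one of
$\delta$, where $z'\in H_k$ and $|j|\leq k$. Then $d_2(z',\delta)\leq13$. So
$z'$ lies inside a smaller slab that extends at most $14$ on each side of
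$\delta$. Join $z'$ to the positive end by a ray in $H_k$ within this smaller
slab. The image of this ray under $g^j$ lies in $U_k$, and it stays inside the
original slab because $\|g^j\|_2\leq12$.

Suppose that an arc of $e_k$ with both ends on a vertical wall goes farther
than $100$ from that wall, as measured by $d_2$. Its projection to $T_2$ then
traverses a segment of the axis of length at least $74$ in both directions.
This contradicts Lemma~\ref{L:ladder}(2). Thus Lemma~\ref{L:bigons} applies
with $\sigma=100$ and $N=1$. The resulting conjugate satisfies
$\|g\|_1\leq3/J$ by Lemma~\ref{L:ladder}(1), and
$\|g^j\|_2\leq12+2\cdot102$.
\end{proof}

\subsection{Proof of Theorem \ref{T:hyperbolic}}\label{SS:hyperbolic}
Fix $0<\sigma<1/100$ with $54\sigma<\varepsilon$. Fix an integer
$m\geq C/\sigma$, and put $M=(2C+1)/\sigma$. Choose $J\geq m$ so large that
$\eta:=3/J$ satisfies
$$
m\eta\leq\sigma\qquad\text{and}\qquad 2M\eta+2C\eta/\sigma<\sigma.
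$$
Let $\kappa=1/(8J)$. By Proposition~\ref{P:fine}, we may assume that
$\|g\|_1\leq\eta$ and $\|g^j\|_2\leq C$ for $|j|\leq J$.

Let $v(z)\in T_2$ be the barycentre of the points $p_2(g^jz)$, $0\leq j<m$.
Then $v$ is within $C$ of $p_2$, and $v\circ g$ is within $\sigma$ of $v$. The
level sets of $v$ may cross a horizontal strip many times. We correct this by
modifying $v$ inside each strip.

\emph{The modification.} On a horizontal strip $A_\lambda$ use flat coordinates
$(x,y)$ with $|y|<\frac12$, and identify the axis of $\lambda$ with $\B R$ by
means of $x$. Put $A(t)=\{|y|<\frac12-t\}$. If $z\in A(\sigma)$, then
$g^jz\in A_\lambda$ for $0\leq j<m$. So on $A(\sigma)$ the map $v$ takes values
in the axis, and $|v-x|\leq C$.

Consider rays $\varrho$ in $A(\sigma)$ along which $x\to+\infty$. Define the
value of such a ray, and a function $\psi$ on $A(\sigma)$, by
$$
\OP{val}(\varrho)=\inf_\varrho v-M\OP{osc}_\varrho y,\qquad
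\psi(z)=\sup\{\OP{val}(\varrho)\mid\varrho\text{ starts at }z\}.
$$
Here $\OP{osc}$ is the supremum minus the infimum. The function $\psi$ is
continuous, since a short segment can be prepended to any ray. It has three
further properties.
\begin{enumerate}
\item[(i)] The horizontal ray shows that $v-2C\leq\psi\leq v$. Consequently, a
ray from $z$ of value greater than $\psi(z)-1$ has $\OP{osc}y<\sigma$.
\item[(ii)] We have $\psi\geq\OP{val}(\varrho)$ at every point of $\varrho$,
because passing to a subray does not decrease the value.
\item[(iii)] We have $|\psi\circ g-\psi|\leq\sigma+2M\eta$ on $A(4\sigma)$.
Indeed, by (i), an almost optimal ray from a point of $A(3\sigma)$ lies in
$A(2\sigma)$. Its images under $g^{\pm1}$ are therefore admissible rays, and
their values are smaller by at most $\sigma+2M\eta$.
\end{enumerate}
Let $\theta(y)\in[0,1]$ be a $(1/\sigma)$-Lipschitz function equal to one on
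$A(6\sigma)$ and to zero outside $A(5\sigma)$. Put $w=(1-\theta)v+\theta\psi$
on each $A(\sigma)$, and $w=v$ elsewhere. Then $w\colon P\to T_2$ is continuous
and equivariant. By (i) and (iii),
$$
d_{T_2}(w(gz),w(z))\leq\sigma+2M\eta+2C\eta/\sigma<2\sigma.
$$

\emph{The vertical ladder.} Let $K=\lceil1/(3\sigma)\rceil$. In the interior of
the edge of $T_2$ corresponding to a vertical wall $\delta$, mark $K$ points
spaced by $2\sigma$, equivariantly, and number them from right to left. Let
$U_k$ be the preimage under $w$ of the open half-tree to the right of the
$k$-th point.

The preimage of a marked point, taken modulo $\Gamma_\delta$, embeds as a
closed subset of $S$. So the frontier of $U_k$ is compact modulo
$\Gamma_\delta$. Following a horizontal wall that crosses $\delta$ shows that
$U_k$ contains the positive end and misses the negative one. Conditions (b) and
(c) are immediate. We thus have a ladder. Let $\B e$ be given by
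Lemma~\ref{L:ladder} with $r=\sigma/4$.

Consider a horizontal strip $A_\lambda$. If $\lambda$ does not cross $\delta$,
then $w(A(\sigma))$ avoids the interior of the edge of $\delta$. So the lines
of $\B e$ parallel to $\delta$ miss $A(2\sigma)$. If $\lambda$ crosses
$\delta$, then $U_k\cap A(6\sigma)$ has the form $\{\psi>s\}$. By (i) and (ii),
every slab of width $3\sigma$ in $A(6\sigma)$ is $r$-passable. In both cases,
no line of $\B e$ crosses a band of width $3\sigma$ between two leaves of
$A(6\sigma)$ in both directions.

Every segment of length $20\sigma$ in $T_1$ contains a subsegment of length
$3\sigma$ at distance more than $6\sigma$ from the vertices. Hence an arc of
$\B e$ with both ends on a horizontal leaf stays within $d_1$-distance
$20\sigma$ of that leaf. Lemma~\ref{L:bigons}, with $N\geq1/\sigma$, gives $h$
with $h(\B e)=c_2^K$ and $\|h\|_1\leq22\sigma$. Finally,
$$
\|hgh^{-1}\|\leq\|hgh^{-1}\|_1+\|hgh^{-1}\|_2
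\leq(\eta+44\sigma)+3/K\leq54\sigma<\varepsilon.\qed
$$

\section{Further results}\label{S:further}

\subsection{Proof of Corollary \ref{C:full}}
A nonzero integral class $\F a$ is nonconstant on a segment of irrational
slope. So $g$ has two $\F a$-Nielsen nonequivalent measures, and the first
assertion follows from \cite[Theorem 1.1]{GK}.

Let $\ell$ be the difference of the endpoints of the segment. Consecutive
convergents of its slope give matrices $A_k\in\OP{SL}_2(\B Z)$ with
$A_k\ell\to0$. The rotation set of $A_k\tilde gA_k^{-1}$ is
$A_k\rho(\tilde g)$, and its diameter tends to zero. By Theorem~\ref{T:torus},
suitable conjugates of $A_kgA_k^{-1}$ come arbitrarily close to the compact
group of translations. Now apply Lemma~\ref{L:distortion} to the group
generated by $\Homeo_0(\B T^2)$ and $\OP{SL}_2(\B Z)$.
\qed

\begin{example}
Let $\ell$ be a constant vector field of irrational slope, and let $\varphi$ be
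the distance to a point $z_0\in\B T^2$. The time-one map of the Lipschitz field
$\varphi\ell$ fixes $z_0$ and preserves the finite measure with density
$1/\varphi$. Its rotation set is a nondegenerate segment parallel to $\ell$, so
Corollary~\ref{C:full} applies.
\hfill$\diamondsuit$
\end{example}

\subsection{The fragmentation norm}
Fix a finite cover of $S$ by open discs. The fragmentation norm of $g$ is the
least number of factors, each supported in one of the discs, needed to write
$g$. Mann and Rosendal \cite{MR} use it to define a second notion of
distortion. For cyclic subgroups on our surfaces, the two notions agree.

\begin{corollary}
An element $g\in\Homeo_0(S)$ is distorted if and only if the fragmentation norm
of $g^n$ is $o(n)$.
\end{corollary}

\begin{proof}
On a finitely generated subgroup, the fragmentation norm is at most a multiple
of the word norm. Conversely, $\OP{diam}\tilde g^n(D)$ is bounded by an affine
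function of the fragmentation norm of $g^n$ \cite{M1,MR}. So sublinear growth
makes $g$ non-spreading, and Theorem~\ref{T:main} applies.
\end{proof}

\begin{remark}
The equivalence of (1) and (2) does not extend to all closed manifolds. Every
element of $\Homeo_0(\B{RP}^2)$ is non-spreading, since the universal cover is
compact. On the other hand, B\"oke \cite{Bo} has constructed nonzero
homogeneous quasimorphisms on this group, and an element on which one of them
does not vanish is undistorted. We make no claim about the other nonorientable
surfaces or about manifolds of higher dimension.
\end{remark}

\section{Appendix: On removing bigons}
We prove Lemma~\ref{L:bigons} by following the usual proof of the bigon
criterion \cite[Section 1.2]{FM} and recording where the curves go.

Keep $\B e$ fixed. Isotope the multicurve $c_j^N$ across an innermost bigon
that it forms with $\B e$, and repeat until no bigon remains. Each move deletes
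two intersection points and leaves the others where they were. It replaces an
arc of the moving curve by an arc running very close to the side of the bigon
that lies in $\B e$.

Let $\delta'$ be the final position of a leaf $\delta\in c_j^N$. By induction,
$\delta'$ consists of arcs of $\delta$ and of arcs very close to arcs of $\B e$
with both endpoints on $\delta$. So $\delta'$ lies within $d_j$-distance
$\sigma'$ of $\delta$, for some $\sigma'<\sigma+1/N$. Each complementary
component of this neighbourhood of $\delta$ misses $\delta'$ and contains
points arbitrarily far from $\delta$. It therefore lies on corresponding sides
of $\delta$ and $\delta'$.

In the absence of bigons, a line of $\B e$ and a line $\delta'$ cross at most
once, and they cross exactly when their ends are linked. The order of the
crossings along each line is determined by the separation properties of the
other system. Hence the plane graph formed by the two systems is equivariantly
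isomorphic to $c_i^K\cup c_j^N$. Extending the isomorphism over the faces gives
a homeomorphism $h$ of $P$ that commutes with $\Gamma$, maps $\B e$ to $c_i^K$,
and maps each $\delta'$ to $\delta$. It descends to an element of $\Homeo_0(S)$
by \cite{Ep}.

If a leaf $\delta\in c_j^N$ separates $z$ from $hz$, then $z$ lies on opposite
sides of $\delta$ and $\delta'$. Thus $d_j(z,\delta)\leq\sigma'$. The leaves of
$c_j^N$ occur at intervals of $1/N$ along every geodesic of $T_j$. It follows
that $d_j(z,hz)\leq\sigma'+1/N\leq\sigma+2/N$.
\qed

\end{document}
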